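\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}

\newcommand{\vp}{\varphi}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ima}{\mathrm{i}}
\newcommand{\dA}{\mathrm{dA}}
\newcommand{\cls}{\mathscr{S}}
\newcommand{\Rop}{\mathrm{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rad}{rad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{subsection}

\begin{document}

\title{Dirichlet symbols and Robinson's $1/2$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

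\begin{abstract}
We prove Robinson's $1/2$ conjecture from 1947: if $\vp$ is a normalized
univalent function on the unit disk, then $\frac12(z\vp)'$ is univalent in
the disk $|z|<\frac12$. The best radius known previously was Barnard's $0.49$.
The proof works with the Dirichlet symbol of the Grunsky operator.
Integrating the nonlinear wave equation along its characteristics, starting
from the diagonal, we express the Euler derivative of the symbol through a
two-point Schwarzian and a two-point nonlinearity. The first is controlled by
the contractivity of the Grunsky operator, and the imaginary part of the
second by Goluzin's rotation theorem.

More generally, for $-1<c\le1$, we show that $c\vp+z\vp'$ is univalent in the
disk of radius $(1+c)/(2+\sqrt{3+c^2})$, and in a strictly larger disk unless
$\vp$ is a rotation of the Koebe function. For large $c$, the Koebe function
ceases to be extremal.
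\end{abstract}

\maketitle

\section{Overview}

This paper settles a radius problem for univalent functions which goes back
to Raphael Robinson \cite{Robinson}. The notation and terminology come from the work of
Debnath and Hedenmalm \cite{DH}, which builds on that of Hedenmalm and
Shimorin \cite{HS}. There, a conformal mapping is replaced by a holomorphic
function on the bidisk, its Dirichlet symbol. This function represents a
contraction on $L^2(\D)$, and it also solves a nonlinear wave equation, which
makes all of its derivatives along the diagonal computable from its diagonal
values. We use the same two properties at a finite distance from the diagonal.

In Section \ref{sec:intro}, we state the classical results which we need,
describe the history of Robinson's conjecture, and formulate the main
theorems. The conjecture says that a certain first order derivative of the
symbol, which we call the \emph{Euler quotient}, omits the value $-1$ in the
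bidisk of radius $\frac12$. Along the diagonal this follows from the
Koebe--Bieberbach inequality, so all the difficulty lies off the diagonal.
In Section \ref{sec:wave}, we integrate the nonlinear wave equation and
obtain the Euler quotient as the product of an exponential and a sine. The
argument of the exponential is confined to a disk, and that of the sine to a
vertical strip. Section \ref{sec:ray} shows that these two restrictions
force the Euler quotient to omit a whole ray of the real axis. Finally, in
Section \ref{sec:radii}, we deduce the conjecture together with its extension
to the transforms $c\vp+z\vp'$, we identify the extremal functions, and we
show that some upper bound on the parameter $c$ is necessary.

\section{Introduction}\label{sec:intro}

\subsection{Basic notation}
Let $\D(0,r)$ be the open disk of radius $r$ about the origin, and put
$\D:=\D(0,1)$. The inner product $\langle\cdot,\cdot\rangle_\D$ of $L^2(\D)$
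is taken with respect to the area measure $\dA$ for which $\D$ has mass $1$.
As in \cite{DH}, the diagonal restriction of a function $q$ on the bidisk
$\D^2$ is written $\oslash q(z):=q(z,z)$. The pseudohyperbolic distance is
denoted by
\begin{equation}\label{eq:rho}
\rho(z,w):=\bigg|\frac{z-w}{1-z\bar w}\bigg|,\qquad\text{so that}\quad
1-\rho(z,w)^2=\frac{(1-|z|^2)(1-|w|^2)}{|1-z\bar w|^2}.
\end{equation}
For $\log(1-z\bar w)$ and $\arg(1-z\bar w)$ we use the principal branches.

If $g$ is holomorphic in $\D$ with $g'(0)\ne0$, its \emph{radius of
univalence} $\rad(g)$ is the largest $r\le1$ for which $g$ is injective on
$\D(0,r)$. We shall use Darboux's theorem, a consequence of the argument
principle: a function which is holomorphic in a neighborhood of a closed
disk and injective on the boundary circle is injective on the closed disk.

\subsection{Conformal mappings: the class $\cls$}
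The class $\cls$ consists of the univalent functions $\vp:\D\to\C$ with
$\vp(0)=0$ and $\vp'(0)=1$. The branch of $\log\vp'$ is the one that
vanishes at the origin. By a \emph{Koebe function} we mean any of the
functions $z/(1+\lambda z)^2$ with $|\lambda|=1$. For $\vp\in\cls$ and
$w\in\D$, the Koebe transform
\begin{equation}\label{eq:koebetransform}
\vp_w(\zeta):=\frac{\vp\big(\frac{\zeta+w}{1+\bar w\zeta}\big)-\vp(w)}
{(1-|w|^2)\vp'(w)}
=\zeta+\bigg(\frac{1-|w|^2}{2}\,\frac{\vp''(w)}{\vp'(w)}-\bar w\bigg)\zeta^2
+\cdots
\end{equation}
is again in $\cls$. Bieberbach's theorem asserts that the second Taylor
coefficient of a function in $\cls$ has modulus at most $2$, with equality
only for the Koebe functions \cite[Chapter 2]{Duren}. When applied to
\eqref{eq:koebetransform}, it gives the Koebe--Bieberbach inequality, and in
particular
\begin{equation}\label{eq:KB}
\re\bigg(1+\frac{z\vp''(z)}{\vp'(z)}\bigg)\ge m(|z|),\qquad\text{where}\quad
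m(r):=\frac{1-4r+r^2}{1-r^2}.
\end{equation}
The function $m$ decreases strictly from $1$ to $-\infty$ on $[0,1)$, and
$m(\frac12)=-1$.

We also need the rotation theorem, which Goluzin \cite{Goluzin36} obtained by
Loewner's method; see \cite[Section 3.7]{Duren}. To state it, we introduce
the continuous function
\begin{equation}\label{eq:Theta}
\Theta(\rho):=
\begin{cases}
2\arcsin\rho,&0\le\rho\le1/\sqrt2,\\[1mm]
\dfrac\pi2+\dfrac12\log\dfrac{\rho^2}{1-\rho^2},\quad&1/\sqrt2\le\rho<1.
\end{cases}
\end{equation}

\begin{thm}\label{thm:rotation}
{\rm(Goluzin)} If $\vp\in\cls$, then
$|\im\log\vp'(\zeta)|\le2\Theta(|\zeta|)$ for all $\zeta\in\D$.
\end{thm}

\subsection{Grunsky operators and their Dirichlet symbols}
Grunsky's inequalities \cite{Grunsky39} express that for $\vp\in\cls$, the
operator
\[
\Gamma_\vp f(z):=\int_\D\bigg(\frac{\vp'(z)\vp'(w)}{(\vp(z)-\vp(w))^2}
-\frac1{(z-w)^2}\bigg)f(w)\,\dA(w)
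\]
is a contraction on $L^2(\D)$. With $s_z(\xi):=(1-\bar z\xi)^{-1}$, its
\emph{Dirichlet symbol} is (see \cite{HS} and \cite[Section 2]{DH})
\begin{equation}\label{eq:Q}
Q_\vp(z,w):=zw\,\langle\Gamma_\vp\bar s_w,s_z\rangle_\D
=\log\frac{zw(\vp(z)-\vp(w))}{(z-w)\vp(z)\vp(w)},\qquad(z,w)\in\D^2.
\end{equation}
Our problem concerns the affine structure of the image plane, and for this
reason we mostly work with the variant
\begin{equation}\label{eq:q}
q_\vp(z,w):=Q_\vp(z,w)+\log\frac{\vp(z)}z+\log\frac{\vp(w)}w
=\log\frac{\vp(z)-\vp(w)}{z-w}.
\end{equation}
All these logarithms vanish at the origin. The function $q_\vp$ is
holomorphic and symmetric on $\D^2$, and $\oslash q_\vp=\log\vp'$.

\subsection{Robinson's $1/2$ conjecture}
For $\vp\in\cls$ and a real parameter $c>-1$, we put
\[
\Rop_c\vp(z):=\frac{c\,\vp(z)+z\vp'(z)}{1+c},\qquad z\in\D,
\]
so that $\Rop_1\vp=\frac12(z\vp)'$. Let $r_c$ be the solution in $(0,1)$ of
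the equation $m(r)=-c$, that is,
\begin{equation}\label{eq:rc}
r_c=\frac{1+c}{2+\sqrt{3+c^2}}.
\end{equation}
Since
\begin{equation}\label{eq:derivative}
(1+c)(\Rop_c\vp)'(z)=\bigg(c+1+\frac{z\vp''(z)}{\vp'(z)}\bigg)\vp'(z),
\end{equation}
the estimate \eqref{eq:KB} shows that $\Rop_c\vp$ is \emph{locally} univalent
in $\D(0,r_c)$. Robinson's conjecture, which originates in his 1947 paper
\cite{Robinson}, asserts that $\Rop_1\vp$ is in fact univalent in the disk of
radius $r_1=\frac12$, for every $\vp\in\cls$. It is discussed in Roger
Barnard's problem survey \cite{BarnardOpen}.

Robinson himself obtained the radius $0.38$. Livingston \cite{Livingston}
confirmed the conjecture for convex, starlike, and close-to-convex $\vp$,
and Bernardi \cite{Bernardi} extended these results to positive integers $c$,
with the radius \eqref{eq:rc}. Barnard and Kellogg \cite{BK} treated the
spirallike functions by convolution methods. For the full class $\cls$ one
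cannot argue by way of starlikeness, as Barnard \cite{Barnard75} found
$\vp\in\cls$ for which $\Rop_1\vp$ fails to be starlike in $\D(0,0.445)$; see
also \cite{Pearce}. The closest earlier work is Barnard's paper
\cite{Barnard78}, where the Grunsky inequalities are used to reach the radius
$0.49$ for all $\vp\in\cls$. To our knowledge, this has remained the best
bound.

\begin{thm}\label{thm:robinson}
{\rm(Robinson's conjecture)} For every $\vp\in\cls$, the function
$\frac12(z\vp)'$ is univalent in $\D(0,\frac12)$. The radius $\frac12$ is
best possible.
\end{thm}

In terms of Taylor coefficients, the theorem says that if $\sum_na_nz^n$
belongs to $\cls$, then so does $\sum_n(n+1)2^{-n}a_nz^n$. It is the instance
$c=1$ of the following result.

\begin{thm}\label{thm:main}
Suppose that $-1<c\le1$ and $\vp\in\cls$. Then $\Rop_c\vp$ is injective on
the closed disk $|z|\le r_c$. In particular,
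\[
\rad(\Rop_c\vp)\ge r_c,
\]
and equality holds if and only if $\vp$ is a Koebe function.
\end{thm}

The proof is given in Subsection \ref{ss:proof}.

\section{The nonlinear wave equation off the diagonal}\label{sec:wave}

\subsection{Integration along the characteristics}
For any holomorphic function $q$ on $\D^2$, we have
\begin{equation}\label{eq:linearization}
\partial_z\partial_w\big((z-w)\e^q\big)=
\e^q\Big((z-w)\big(\partial_z\partial_wq+(\partial_zq)(\partial_wq)\big)
-\partial_zq+\partial_wq\Big).
\end{equation}
The left-hand side vanishes for $q=q_\vp$. Hence $q_\vp$ solves the
\emph{nonlinear wave equation}
\begin{equation}\label{eq:wave}
\partial_z\partial_wq+(\partial_zq)(\partial_wq)
=\frac{\partial_zq-\partial_wq}{z-w}
\end{equation}
of \cite{HS}, in the form which is used in \cite{DH} for the exterior disk.
The transform $\Rop_c$ is related to the first derivatives of $q_\vp$ in the
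following way.

\begin{defn}
The \emph{Euler quotient} of $\vp\in\cls$ is the symmetric holomorphic
function
\[
E_\vp(z,w):=1+(z\partial_z+w\partial_w)q_\vp(z,w)
=\frac{z\vp'(z)-w\vp'(w)}{\vp(z)-\vp(w)},\qquad(z,w)\in\D^2.
\]
\end{defn}

Its diagonal restriction is $\oslash E_\vp=1+z\vp''/\vp'$, and
\begin{equation}\label{eq:difference}
(1+c)\big(\Rop_c\vp(z)-\Rop_c\vp(w)\big)
=\big(c+E_\vp(z,w)\big)\big(\vp(z)-\vp(w)\big).
\end{equation}
Our task is therefore to show that $E_\vp$ omits the value $-c$. We first
remove the derivatives from $E_\vp$ with the aid of the wave equation. Put
\begin{equation}\label{eq:alphabeta}
\begin{aligned}
\alpha_\vp(z,w)&:=\tfrac12\big(\oslash q_\vp(z)-\oslash q_\vp(w)\big),\\
\beta_\vp(z,w)&:=\tfrac12\big(\oslash q_\vp(z)+\oslash q_\vp(w)\big)
-q_\vp(z,w).
\end{aligned}
\end{equation}

\begin{prop}\label{prop:integrated}
If $\vp\in\cls$, and $z,w\in\D$ are distinct, then
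\[
E_\vp(z,w)=\e^{\beta}\,\frac{z\,\e^{\alpha}-w\,\e^{-\alpha}}{z-w},
\qquad\text{where}\quad\alpha=\alpha_\vp(z,w),\quad\beta=\beta_\vp(z,w).
\]
\end{prop}

\begin{proof}
Write $q=q_\vp$. By \eqref{eq:linearization} and \eqref{eq:wave}, the function
\[
\partial_z\big((z-w)\e^q\big)=\e^q\big(1+(z-w)\partial_zq\big)
\]
does not depend on $w$, so it equals its value $\e^{\oslash q(z)}$ at $w=z$.
In the same way, $\e^q(1-(z-w)\partial_wq)=\e^{\oslash q(w)}$. In the
notation \eqref{eq:alphabeta}, these two relations read
\[
1+(z-w)\partial_zq=\e^{\beta+\alpha},\qquad
1-(z-w)\partial_wq=\e^{\beta-\alpha}.
\]
We multiply the first by $z$ and the second by $w$, subtract, and divide by
$z-w$.
\end{proof}

\begin{rem}
As $w\to z$, we have
\[
\frac{\alpha_\vp(z,w)}{z-w}\to\frac12\,\frac{\vp''(z)}{\vp'(z)},\qquad
\frac{\beta_\vp(z,w)}{(z-w)^2}\to
\frac12\oslash(\partial_z\partial_wq_\vp)(z)=\frac1{12}\,\mathrm{S}(\vp)(z),
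\]
where $\mathrm S(\vp)$ is the Schwarzian derivative. Thus $\alpha_\vp$ and
$\beta_\vp$ are two-point versions of the first two diagonal jets studied in
\cite{DH}, the nonlinearity and the Schwarzian.
\end{rem}

\subsection{Bounds on the two-point Schwarzian and nonlinearity}
Both of the following estimates are classical. The first is a case of
Goluzin's form of the Grunsky inequalities \cite[Chapter 4]{Duren}, and the
second is the invariant form of the rotation theorem. We include the short
derivations, since the branches of the logarithms matter.

\begin{lem}\label{lem:bounds}
Let $\vp\in\cls$ and $z,w\in\D$, and write $\rho=\rho(z,w)$. Then

\noindent{$(a)$} $\displaystyle|\beta_\vp(z,w)|\le\frac12\log\frac1{1-\rho^2}$,
and

\noindent{$(b)$} $\big|\im\alpha_\vp(z,w)+\arg(1-z\bar w)\big|\le\Theta(\rho)$.
\end{lem}

\begin{proof}
The one-variable terms in \eqref{eq:q} cancel when we form $\beta_\vp$. With
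$h:=\bar zs_z-\bar ws_w$, the formula \eqref{eq:Q} and the symmetry of
$Q_\vp$ then give
\[
2\beta_\vp(z,w)=Q_\vp(z,z)-2Q_\vp(z,w)+Q_\vp(w,w)
=\langle\Gamma_\vp\bar h,h\rangle_\D.
\]
As $\Gamma_\vp$ is a contraction, the modulus of this expression is at most
\[
\|h\|_{L^2(\D)}^2=\sum_{n=1}^{+\infty}\frac{|z^n-w^n|^2}{n}
=\log\frac{|1-z\bar w|^2}{(1-|z|^2)(1-|w|^2)},
\]
and $(a)$ follows from \eqref{eq:rho}.

For $(b)$, we put $\zeta:=(z-w)/(1-z\bar w)$. Differentiation of
\eqref{eq:koebetransform} shows that
\[
\log\vp_w'(\zeta)=2\alpha_\vp(z,w)+2\log(1-z\bar w)-2\log(1-|w|^2).
\]
Indeed, the two sides are holomorphic functions of $z\in\D$ with the same
exponential, and both vanish at $z=w$. Since $|\zeta|=\rho$, it remains to
take imaginary parts and to apply Theorem \ref{thm:rotation} to $\vp_w$.
\end{proof}

\subsection{Two points on a circle}
By Darboux's theorem, we need only consider pairs of points with
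$|z|=|w|=r$. For $0<r<1$, we write
\begin{equation}\label{eq:kl}
k:=\frac{1+r^2}{2r},\qquad \ell:=\frac{1-r^2}{2r},
\qquad\text{so that}\quad\ell\,m(r)=k-2.
\end{equation}
The next proposition contains everything that we shall use about $\vp$ off
the diagonal.

\begin{prop}\label{prop:sine}
Let $\vp\in\cls$, and let $z,w$ be distinct points with $|z|=|w|=r<1$. Then
$\rho:=\rho(z,w)$ satisfies $0<\rho\le1/k$. Moreover, if
\[
\gamma:=\arcsin(k\rho),\qquad L:=\frac12\log\frac1{1-\rho^2},
\]
then there exist $u,v\in\C$ such that
\begin{equation}\label{eq:sine}
\ell\rho\,E_\vp(z,w)=-\e^{-v}\sin u,\qquad
|\re u+\gamma|\le\Theta(\rho),\qquad|v-L|\le L.
\end{equation}
\end{prop}

\begin{proof}
Since $E_\vp$ and $\rho$ are symmetric, we may assume that
$z=\e^{2\ima\theta}w$ with $0<\theta\le\pi/2$. Then
$z\bar w=r^2\e^{2\ima\theta}$ and $|z-w|=2r\sin\theta$. With
$d:=|1-z\bar w|$, we read off from \eqref{eq:rho} that
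\begin{equation}\label{eq:geometry}
\rho=\frac{2r\sin\theta}{d},\qquad\e^{-L}=\frac{1-r^2}{d},
\qquad\text{and hence}\quad\ell\rho=\e^{-L}\sin\theta.
\end{equation}
The angle $\gamma':=\theta-\arg(1-z\bar w)$ lies in $(-\pi/2,\pi)$, and
\[
\e^{\ima\gamma'}=\frac{\e^{\ima\theta}-r^2\e^{-\ima\theta}}{d}
=\frac{(1-r^2)\cos\theta}{d}+\ima k\rho.
\]
The real part is nonnegative and the imaginary part is positive. It follows
that $k\rho\le1$ and that $\gamma'=\arcsin(k\rho)=\gamma$.

Next, Proposition \ref{prop:integrated} gives
\[
E_\vp(z,w)=\e^\beta\,\frac{\sinh(\alpha+\ima\theta)}{\ima\sin\theta}
=\e^\beta\,\frac{\sin(\theta-\ima\alpha)}{\sin\theta}.
\]
In view of \eqref{eq:geometry}, this is the identity in \eqref{eq:sine}, with
$u:=\ima\alpha-\theta$ and $v:=L-\beta$. As
$\re u+\gamma=-\im\alpha-\arg(1-z\bar w)$, the two inequalities in
\eqref{eq:sine} are those of Lemma \ref{lem:bounds}.
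\end{proof}

\begin{rem}
Consider the Koebe function $\vp(z)=z/(1+z)^2$ at a pair of conjugate points
$z=r\e^{\ima\theta}$, $w=\bar z$. Here $Q_\vp(z,w)=\log(1-zw)$, which gives
$\beta=L$, while
\[
\im\alpha+\arg(1-z\bar w)=2\arg\frac{1-z}{1+z}=-2\arcsin\rho.
\]
So, for $\rho\le1/\sqrt2$, the two inequalities in \eqref{eq:sine} become
equalities at the same time. This is why we can estimate $u$ and $v$
separately and still arrive at a sharp result.
\end{rem}

\section{A ray omitted by the Euler quotient}\label{sec:ray}

\subsection{Two elementary inequalities}
The condition $r\le\frac12$ is the same as $k\ge\frac54$. Our first lemma
locates the right edge of the strip which contains $u$.

\begin{lem}\label{lem:strip}
Suppose that $k\ge\frac54$ and $0<\rho\le1/k$, and put
$\omega:=\Theta(\rho)-\arcsin(k\rho)$. Then $|\omega|<\pi/2$ and
\begin{equation}\label{eq:strip1}
\sin\omega<(2-k)\rho.
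\end{equation}
If $k\ge2$, we have in addition that
\begin{equation}\label{eq:strip2}
\sin\omega<-\frac{(k-2)\rho}{1-\rho^2}.
\end{equation}
\end{lem}

\begin{proof}
Since $\Theta(\rho)>0$, we always have $\omega>-\pi/2$.

\noindent{\sc Case I}: $\rho\le1/\sqrt2$. Here
$\omega<2\arcsin\rho\le\pi/2$. By the subtraction formula for the sine and
the inequality between the arithmetic and geometric means,
\begin{align*}
\sin\omega&=2\rho\sqrt{(1-\rho^2)(1-k^2\rho^2)}-k\rho(1-2\rho^2)\\
&\le\rho\big(2-(1+k^2)\rho^2\big)-k\rho(1-2\rho^2)
=(2-k)\rho-(k-1)^2\rho^3,
\end{align*}
which gives \eqref{eq:strip1}. If $k\ge2$, then $\rho\le\frac12$, so we are
necessarily in the present case, and
\[
(k-1)^2>2(k-2)\ge\frac{k-2}{1-\rho^2}.
\]
Inserting this in the preceding estimate, we obtain \eqref{eq:strip2}.

\noindent{\sc Case II}: $\rho>1/\sqrt2$. Now $\frac54\le k<\sqrt2$ and
$\rho\le\frac45$. Both $\omega<\pi/2$ and \eqref{eq:strip1} will follow from
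the inequality
\begin{equation}\label{eq:caseII}
\Theta(\rho)<\arcsin(k\rho)+\arcsin((2-k)\rho).
\end{equation}
As the arcsine is convex on $[0,1]$, the right-hand side increases with $k$
in the range considered. It is therefore enough to show that
\[
H(\rho):=\arcsin\frac{5\rho}4+\arcsin\frac{3\rho}4-\Theta(\rho)
\]
is positive for $1/\sqrt2\le\rho\le\frac45$. Case I, with $k=\frac54$, tells
us that $H(1/\sqrt2)>0$. For $1/\sqrt2<\rho<\frac45$, we have
\[
H'(\rho)=\frac5{\sqrt{16-25\rho^2}}+\frac3{\sqrt{16-9\rho^2}}
-\frac1{\rho(1-\rho^2)}.
\]
Each of the three fractions increases on this interval, and so
\[
H'(\rho)\ge\sqrt{\frac{50}7}+\sqrt{\frac{18}{23}}-\frac{125}{36}
>\frac83+\frac56-\frac{125}{36}=\frac1{36}.
\]
Hence $H$ stays positive, and \eqref{eq:caseII} holds.
\end{proof}

The second lemma concerns the disk which contains $v$.

\begin{lem}\label{lem:disk}
Suppose that $0<L\le\frac{11}{20}$ and that $v=a+\ima b$, with $a,b\in\R$,
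satisfies $|v-L|\le L$. Then
\[
\e^{2a}\Big(1-\frac{25}{16}\,b^2\Big)\ge1.
\]
\end{lem}

\begin{proof}
The hypothesis gives $0\le a\le2L$ and $b^2\le a(2L-a)$. Moreover,
\[
(2L-a)(1+2a)=2(2L-a)\big(a+\tfrac12\big)\le2\big(L+\tfrac14\big)^2
\le\frac{32}{25}.
\]
Consequently $\frac{25}{16}b^2\le2a/(1+2a)$, so that
$1-\frac{25}{16}b^2\ge1/(1+2a)\ge\e^{-2a}$.
\end{proof}

\subsection{The basic estimate}
We can now show that, as far as real values of the Euler quotient are
concerned, the diagonal bound \eqref{eq:KB} persists off the diagonal, and
even becomes strict there.

\begin{thm}\label{thm:ray}
Suppose that $\vp\in\cls$ and $0<r\le\frac12$. If $z\ne w$ and $|z|=|w|=r$,
then
\[
E_\vp(z,w)\notin(-\infty,m(r)].
\]
\end{thm}

\begin{proof}
Assume, on the contrary, that $E_\vp(z,w)$ is real and at most $m(r)$. We use
the notation of Proposition \ref{prop:sine}, and put
$t:=-\ell\rho\,E_\vp(z,w)$. By \eqref{eq:kl} and \eqref{eq:sine}, the real
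number $t$ satisfies
\begin{equation}\label{eq:t}
\sin u=t\,\e^{v},\qquad t\ge(2-k)\rho.
\end{equation}
We have $k\ge\frac54$ and $\rho\le1/k\le\frac45$, and hence
$L\le\log\frac53<\frac{11}{20}$. Write $u=\xi+\ima\eta$ and $v=a+\ima b$, and
let $\omega=\Theta(\rho)-\gamma$ be as in Lemma \ref{lem:strip}. Since
$\gamma\le\pi/2$, the bound on $\re u$ in \eqref{eq:sine} gives
\[
-\pi-\omega\le-2\gamma-\omega\le\xi\le\omega.
\]
In other words, $|\xi+\frac\pi2|\le\omega+\frac\pi2<\pi$. As the cosine
decreases on $[0,\pi]$, we conclude that
\begin{equation}\label{eq:xi}
\sin\xi\le\sin\omega.
\end{equation}

\noindent{\sc Case I}: $t\le0$. By \eqref{eq:t}, this requires that $k\ge2$
and $|t|\le(k-2)\rho$. From \eqref{eq:xi} and \eqref{eq:strip2}, together
with $a\le2L$, we get
\[
|\sin u|\ge|\sin\xi|>\frac{(k-2)\rho}{1-\rho^2}\ge|t|\,\e^{2L}\ge|t\,\e^v|,
\]
which contradicts \eqref{eq:t}.

\noindent{\sc Case II}: $t>0$. The real and imaginary parts of the equation
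in \eqref{eq:t} are
\begin{equation}\label{eq:parts}
\sin\xi\,\cosh\eta=t\,\e^a\cos b,\qquad\cos\xi\,\sinh\eta=t\,\e^a\sin b.
\end{equation}
As $|b|\le L<\pi/2$, the first of these shows that $\sin\xi>0$. On the other
hand, \eqref{eq:xi} and \eqref{eq:strip1} give $\sin\xi<(2-k)\rho$. The
positive number $(2-k)\rho$ is at most $t$, and it is also at most
$\frac34\cdot\frac45=\frac35$. Thus
\begin{equation}\label{eq:sinxi}
0<\sin\xi<t,\qquad\cos^2\xi>\frac{16}{25}.
\end{equation}
We now eliminate $\eta$ from \eqref{eq:parts}:
\[
1=\cosh^2\eta-\sinh^2\eta
=t^2\e^{2a}\bigg(\frac{\cos^2b}{\sin^2\xi}-\frac{\sin^2b}{\cos^2\xi}\bigg)
=\frac{t^2}{\sin^2\xi}\;\e^{2a}\bigg(1-\frac{\sin^2b}{\cos^2\xi}\bigg).
\]
By \eqref{eq:sinxi} and Lemma \ref{lem:disk}, the right-hand side is at least
\[
\frac{t^2}{\sin^2\xi}\;\e^{2a}\Big(1-\frac{25}{16}\,b^2\Big)
\ge\frac{t^2}{\sin^2\xi}>1.
\]
We have reached a contradiction in this case as well, and the theorem follows.
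\end{proof}

\begin{rem}
The argument uses no bound on $\eta=\re\alpha_\vp$, that is, on the
distortion $|\vp'(z)/\vp'(w)|$. This is possible because we exclude a ray
rather than a half-plane: the assumption that $E_\vp(z,w)$ is real provides
the extra equation which eliminates $\eta$.
\end{rem}

\section{Radii of univalence}\label{sec:radii}

\subsection{The proof of Robinson's conjecture}\label{ss:proof}
We first translate Theorem \ref{thm:ray} into a statement about the
transforms $\Rop_c$.

\begin{cor}\label{cor:injective}
If $\vp\in\cls$ and $c>-1$, then $\Rop_c\vp$ is injective on the closed disk
$|z|\le\min\{r_c,\frac12\}$.
\end{cor}

\begin{proof}
Put $r:=\min\{r_c,\frac12\}$. Then $-c=m(r_c)\le m(r)$, so Theorem
\ref{thm:ray} shows that $c+E_\vp(z,w)\ne0$ for distinct points $z,w$ on the
circle of radius $r$. By \eqref{eq:difference}, the function $\Rop_c\vp$ is
injective on that circle, and Darboux's theorem applies.
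\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:robinson} and \ref{thm:main}]
For $-1<c\le1$ we have $r:=r_c\le\frac12$, and the injectivity of $\Rop_c\vp$
on the closed disk $|z|\le r$ is given by Corollary \ref{cor:injective}. It
remains to determine when $\rad(\Rop_c\vp)=r$.

If $\vp(z)=z/(1+z)^2$, then $1+r\vp''(r)/\vp'(r)=m(r)=-c$. By
\eqref{eq:derivative}, the derivative of $\Rop_c\vp$ vanishes at $r$, so that
$\rad(\Rop_c\vp)=r$. Since $\Rop_c$ commutes with the rotations
$\vp(z)\mapsto\bar\lambda\vp(\lambda z)$, $|\lambda|=1$, the same holds for
every Koebe function.

Conversely, suppose that $\rad(\Rop_c\vp)=r$. There are then points
$z_n\ne w_n$ of $\D$, of modulus less than $r+1/n$, with
$\Rop_c\vp(z_n)=\Rop_c\vp(w_n)$. Along a subsequence both sequences converge,
and the injectivity on the closed disk forces the two limits to coincide.
The common limit is a zero of $(\Rop_c\vp)'$, and hence it has modulus $r$.
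After a rotation we may assume that it is the point $r$. Then
\eqref{eq:derivative} gives
\[
\frac{r\vp''(r)}{\vp'(r)}=m(r)-1=\frac{2r^2-4r}{1-r^2},
\]
which means that the second coefficient of the Koebe transform
\eqref{eq:koebetransform} at $w=r$ equals $-2$. By Bieberbach's theorem, this
transform is
\[
\frac{\zeta}{(1+\zeta)^2}
=\frac14-\frac14\bigg(\frac{1-\zeta}{1+\zeta}\bigg)^2.
\]
For $\zeta=(z-r)/(1-rz)$, the quotient $(1-\zeta)/(1+\zeta)$ is a constant
multiple of $(1-z)/(1+z)$. Thus $\vp$ is an affine function of
$z/(1+z)^2$, and the normalization leaves only $\vp(z)=z/(1+z)^2$. This
proves Theorem \ref{thm:main}, and the choice $c=1$ gives Theorem
\ref{thm:robinson}.
\end{proof}

\subsection{Large values of the parameter}
Let
\[
r^\star(c):=\inf_{\vp\in\cls}\rad(\Rop_c\vp),\qquad c>-1.
\]
The Koebe function shows that $r^\star(c)\le r_c$ for all $c>-1$. We have
proved that equality holds for $c\le1$, and that $r^\star(c)\ge\frac12$ for
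$c\ge1$. In view of Bernardi's theorem \cite{Bernardi} for the
close-to-convex functions, one might expect equality for every $c$. This is
false. To see why, we use another theorem of Grunsky \cite{Grunsky32} (see
also \cite[Chapter IV]{GoluzinBook}): for fixed $0<r<1$, the values of
$\log(r\vp'(r)/\vp(r))$, as $\vp$ runs through $\cls$, fill the closed disk
about the origin of radius $\log\frac{1+r}{1-r}$.

\begin{prop}\label{prop:large}
For $c>0$, we have
\[
r^\star(c)\le\tanh\Big(\tfrac12\sqrt{(\log c)^2+\pi^2}\Big).
\]
In particular, $r^\star(c)<r_c$ for $c\ge1000$.
\end{prop}

\begin{proof}
Let $r$ denote the right-hand side, so that
$\log\frac{1+r}{1-r}=|\log c+\ima\pi|$. By Grunsky's theorem, there exists
$\vp\in\cls$ with $r\vp'(r)/\vp(r)=-c$. Then $\Rop_c\vp(r)=0=\Rop_c\vp(0)$,
and hence $\rad(\Rop_c\vp)\le r$.

In terms of $y=(1+r_c)/(1-r_c)$, the equation $m(r_c)=-c$ reads
$y^2-2cy-3=0$, so that $y=c+\sqrt{c^2+3}>2c$. It follows that $r<r_c$ as soon
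as
\[
\pi^2\le(\log2c)^2-(\log c)^2=(2\log c+\log2)\log2.
\]
For $c\ge1000$, the right-hand side exceeds $(13.8+0.69)\cdot0.69>9.9>\pi^2$.
\end{proof}

So, for large $c$, the radius of univalence is governed by pairs of distinct
points, and no longer by the diagonal. We do not know where the change takes
place.

\begin{problem}
Find the largest number $c_0$ such that $r^\star(c)=r_c$ for all $-1<c<c_0$.
By Theorem \ref{thm:main} and Proposition \ref{prop:large}, we have
$1\le c_0\le1000$.
\end{problem}

\end{document}
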